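\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ENLS}{\mathcal{E}_{\rm nls}}
\newcommand{\eNLS}{e_{\rm nls}}

\title[Attractive Bose gases up to the Gross--Pitaevskii scale]{The nonlinear Schr\"odinger functional for attractive Bose gases, up to the Gross--Pitaevskii scale}
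\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear Schr\"odinger functional for $N$ trapped bosons whose interaction, of range $\ell$ and integral $a/(N-1)$, may be attractive. In two dimensions we reach $\ell=e^{-\kappa N}$. The limiting coupling constant is then $a/(1+a\kappa/4\pi)$, and we find the exact value of $\kappa$ beyond which the gas collapses. In three dimensions, for classically stable potentials of finite range with $a>0$, we cover $\ell=N^{-\beta}$ for all $0<\beta<1$, as well as the Gross--Pitaevskii limit at weak coupling. The condition $a>0$ cannot be dropped. The proofs rest on the conditional distribution of one particle given the positions of some of the others.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A dilute Bose--Einstein condensate in $\R^d$, $d=2,3$, is commonly described by minimizing the nonlinear Schr\"odinger (NLS) functional
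\begin{equation}\label{eq:nls}
\ENLS^g[u]=\int_{\R^d}|(\nabla+iA)u|^2+V|u|^2+\frac g2|u|^4,\qquad \eNLS(g)=\inf_{\|u\|_2=1}\ENLS^g[u].
\end{equation}
Here $V$ is a trap, $A$ accounts for rotation or a magnetic field, and $g$ is an effective coupling constant. The microscopic model is the Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N h_j+\frac1{N-1}\sum_{i<j}w_\ell(x_i-x_j),\qquad h=-(\nabla+iA)^2+V,\quad w_\ell=\ell^{-d}w(\cdot/\ell),
\end{equation}
on $L^2_{\rm sym}(\R^{dN})$, with a range $\ell=\ell_N\to0$. Let $E(N)$ be its ground state energy and $a=\int w$. One would like to know how fast $\ell$ may tend to zero for $E(N)/N$ to converge to $\eNLS(g)$, and with which $g$.

For $w\ge0$ the theory extends to the Gross--Pitaevskii (GP) regime, where pair correlations change $g$ \cite{LSY00,LSY01,LS02,LS06}. This regime is $\ell\sim N^{-1}$ in 3D and $|\log\ell|\sim N$ in 2D. When $w$ has a negative part, even stability of the second kind, $E(N)\ge-CN$, is a problem. Lewin, Nam and Rougerie \cite{LNR16} identified the natural stability conditions on $w$ and obtained the limit with $g=a$ for $\ell=N^{-\beta}$, with at best $\beta<1/4$ in 2D and $\beta<2/15$ in 3D. They expected the same limit for all $0<\beta<1$. The later results are as follows.
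\begin{itemize}
\item In 2D the range was enlarged in \cite{LNR17}, and to $\beta<1$ by Nam and Rougerie \cite{NR}. Junge and Visconti \cite{JV} reached every $\beta>0$, and also $\ell=\exp(-N^\nu)$ with $\nu<1$. In all these cases $g=a$.
\item In 3D, Triay \cite{Triay} obtained $\beta<1/3+s/(45+42s)$ for traps growing like $|x|^s$, and \cite{NR} gives $\beta<9/26$. Both bounds are below $5/14$. For the homogeneous gas, Lee \cite{Lee} and Yin \cite{Yin} found the low density energy of potentials with a sufficiently small negative part.
\end{itemize}
A related question concerns $N$ bosons in the plane with point interactions. Rajeev \cite{Rajeev} and Hammer and Son \cite{HS} predicted the exponential growth rate of their binding energy, the latter by means of a scale-dependent coupling constant. Li and Wang \cite{LW} obtained nearly optimal bounds, and Frank and Seiringer \cite{FS} proved the prediction.

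\medskip

In this paper we take the derivation of \eqref{eq:nls} to the GP scale in both dimensions, with no sign condition on $w$. In 2D we treat $\ell=e^{-\kappa N}$ for every finite $\kappa$ other than one critical value, which separates convergence from collapse. In 3D we confirm the expectation of \cite{LNR16} for potentials of finite range with $a>0$, and disprove it for $a=0$.

Our lower bounds use the distribution $P=|\Psi|^2$ of the positions, whose Fisher information is controlled by the kinetic energy (see \cite{Kiessling} for an earlier use of this in a mean-field limit). In 2D we condition on about $\sqrt N$ positions. The resulting one-particle density plays the role of the condensate. The Fisher information that it does not account for is spent on two-body scattering, by completing a square as in proofs of many-particle Hardy inequalities \cite{HHLT}. This leaves a Hartree functional with a renormalized potential, in which the running coupling of \cite{HS} appears. That conditioning on a few variables decorrelates the others is a known principle \cite{RT,BH}. Its entropic form underlies \cite{NR,JV} and costs the logarithm of a dimension. The form proved here is invariant under dilations, which is why it reaches exponentially small ranges.

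In 3D we apply classical stability with weights adapted to the configuration. This disposes of dense clusters, and the other particles are treated as fixed scatterers, following Dyson \cite{Dyson} and \cite{LY,LS02}. In both dimensions the vector potential is restored at the end, through the quantum de Finetti theorem.

\section{Main results}

Throughout, $w$ is real and even, and
\begin{equation}\label{eq:AV}
A\in L^2_{\rm loc}(\R^d,\R^d),\qquad 0\le V\in L^1_{\rm loc}(\R^d),\qquad \lim_{|x|\to\infty}V(x)=\infty.
\end{equation}
Operators are defined by their quadratic forms. Then $h$ has compact resolvent, and $C_c^\infty$ is a form core \cite{Simon}.

\subsection{Two dimensions}

We assume that $w\in L^1\cap L^q(\R^2)$ for some $1<q<\infty$, and that $w$ is strictly Hartree-stable in the sense of \cite{LNR16}: for some $\eta>0$,
\begin{equation}\label{eq:stab2}
\frac12\iint w(x-y)|u(x)|^2|u(y)|^2\,dx\,dy\ge-(1-\eta)\|u\|_2^2\|\nabla u\|_2^2\qquad\forall u\in H^1(\R^2).
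\end{equation}
Let $a^*$ be the best constant in $\frac{a^*}2\|u\|_4^4\le\|u\|_2^2\|\nabla u\|_2^2$, see \cite{Weinstein}. Condition \eqref{eq:stab2} implies $a>-a^*$, and it follows from the condition $\int w_-<a^*$ used in \cite{JV}. Define
\[
g_2(\kappa)=\frac{a}{1+a\kappa/(4\pi)},\qquad
\kappa^*=\begin{cases}4\pi\big(\frac1{|a|}-\frac1{a^*}\big)&\text{if }a<0,\\ \infty&\text{if }a\ge0.\end{cases}
\]
For $a<0$, the function $g_2$ decreases from $a$ to $-a^*$ on $[0,\kappa^*]$.

\begin{theorem}[\textbf{NLS limit and collapse in 2D}]\label{thm:2D}\mbox{}\\
Let $d=2$, let $w$ be as above, and suppose that $\ell\to0$ with
\begin{equation}\label{eq:scal2}
N^{-1}|\log\ell|\to\kappa\in[0,\infty].
\end{equation}

\noindent{\rm(i)} If $\kappa<\kappa^*$, then $E(N)/N\to\eNLS(g_2(\kappa))>-\infty$.

\noindent{\rm(ii)} If $\kappa>\kappa^*$, then $E(N)/N\to-\infty$.
\end{theorem}

All the scalings of \cite{LNR16,LNR17,NR,JV} have $\kappa=0$. Part (ii) shows that Hartree stability stops being sufficient for many-body stability at $\kappa^*$. The proof also gives the binding energy without a trap.

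\begin{corollary}[\textbf{Binding energy in the plane}]\label{cor:free}\mbox{}\\
Let $w$ be as above, with $a<0$. Let $E_0(N)$ be the bottom of the spectrum of \eqref{eq:H} for $A=0$, $V=0$ and $\ell=1$. Then
\[
\lim_{N\to\infty}N^{-1}\log\big(-E_0(N)\big)=-8\pi\big(1/|a|-1/a^*\big).
\]
\end{corollary}

This is the analogue of the theorem of \cite{FS} for a potential of fixed range. For smooth compactly supported $w\le0$, the bound $-E_0(N)\le C\exp(-N^\nu)$, $\nu<1$, is one step in that paper.

\subsection{Three dimensions}

We assume that $w$ is bounded and has compact support, which we place in the unit ball by rescaling $\ell$. We also assume classical stability:
\begin{equation}\label{eq:stab3}
\iint w(x-y)\rho(x)\rho(y)\,dx\,dy\ge0\qquad\text{for all }0\le\rho\in L^1(\R^3).
\end{equation}
This is necessary for $E(N)\ge-CN$ and implies $a\ge0$ \cite{LNR16}. Set $g_3(0)=a$ and, for $\lambda>0$,
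\begin{equation}\label{eq:g3}
g_3(\lambda)=\inf_{\varphi\in C_c^\infty(\R^3,\R)}\int\frac2\lambda|\nabla\varphi|^2+w(1+\varphi)^2 .
\end{equation}
Thus $\lambda g_3(\lambda)/(8\pi)$ is the scattering length of $\lambda w$.

\begin{theorem}[\textbf{NLS and GP limits in 3D}]\label{thm:3D}\mbox{}\\
Let $d=3$ and let $w$ be as above.

\noindent{\rm(i)} If $a>0$, there is $\lambda_0>0$, depending only on $w$, such that $E(N)/N\to\eNLS(g_3(\lambda))$ whenever $\ell\to0$ and
\begin{equation}\label{eq:scal3}
(N\ell)^{-1}\to\lambda\in[0,\lambda_0).
\end{equation}
In particular $E(N)/N\to\eNLS(a)$ for $\ell=N^{-\beta}$ and every $0<\beta<1$.

\noindent{\rm(ii)} If $a=0$, $w\neq0$ and $\ell=N^{-\beta}$ with $5/6<\beta<1$, then $E(N)/N\to-\infty$.
\end{theorem}

An example for (ii) is $w=\zeta*\zeta$, with $\zeta\in C_c^\infty$ real, even and of integral zero.

\subsection{Convergence of states}

From now on $g$ stands for $g_2(\kappa)$ or $g_3(\lambda)$. Reduced density matrices $\Gamma^{(p)}$ are normalized to have trace one.

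\begin{theorem}[\textbf{Condensation}]\label{thm:states}\mbox{}\\
In the setting of Theorem~\ref{thm:2D}(i) or~\ref{thm:3D}(i), let $\Gamma_N$ be bosonic states with $\Tr[H_N\Gamma_N]=E(N)+o(N)$. There is a Borel probability measure $\mu$ on the minimizers of $\ENLS^g$ such that, along a subsequence,
\begin{equation}\label{eq:deF}
\Gamma_N^{(p)}\to\int|u^{\otimes p}\rangle\langle u^{\otimes p}|\,d\mu(u)\quad\text{in trace norm, for all }p\ge1.
\end{equation}
If the minimizer is unique up to a phase, the whole sequence converges.
\end{theorem}

\begin{remark}[What is not covered]
Unlike \cite{LNR16}, we give no convergence rates. We do not treat $\kappa=\kappa^*$ or $\lambda\ge\lambda_0$. In 3D we need compact support, which \cite{LNR16,Triay} do not require in their ranges of $\beta$.\hfill$\triangle$
\end{remark}

Section~\ref{sec:cond} states the main lower bound. It is proved in Section~\ref{sec:2D} for $d=2$ and in Section~\ref{sec:3D} for $d=3$. Section~\ref{sec:limit} contains the upper bounds and completes all the proofs.

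\section{Conditional densities}\label{sec:cond}

We write $W_\ell=\ell^{-d}W(\cdot/\ell)$ for any function $W$, and $\phi_r=|B_r|^{-1}\one_{B_r}$, where $B_r=B(0,r)$.

Let $P$ be a symmetric probability density on $(\R^d)^N$ with $\sqrt P\in H^1$. Let $(X_1,\dots,X_N)$ have law $P$, and put $Y=X_N$. Define
\[
T=\|\nabla_N\sqrt P\|_2^2,\qquad \cF(P)=T+\tfrac12\E\,w_\ell(Y-X_1).
\]
For $0\le k\le N-1$, let $\rho_k$ be the conditional density of $Y$ given $X_1,\dots,X_k$, and let $f_k=\sqrt{\rho_k}$. The sequence $(\rho_k)$ is a martingale. The random vector $S=(\nabla_NP/2P)(X_1,\dots,X_N)$ satisfies $\E|S|^2=T$. Since $\nabla_NP\in L^1$, marginals can be differentiated under the integral, and so
\begin{equation}\label{eq:score}
S_k:=\E[S\,|\,X_1,\dots,X_k,Y]=\frac{\nabla\rho_k}{2\rho_k}(Y),\qquad \E\|\nabla f_k\|_2^2=\E|S_k|^2\le T,
\end{equation}
with equality for $k=N-1$.

Fix $w$ and $\kappa$ as in Theorem~\ref{thm:2D}(i), or $w$ and $\lambda$ as in Theorem~\ref{thm:3D}(i). A sequence of pairs $(N,\ell)$ is \emph{admissible} if $N\to\infty$, $\ell\to0$, and \eqref{eq:scal2} or \eqref{eq:scal3} holds with this value of $\kappa$ or $\lambda$. Limits are taken along such a sequence, whose index we omit.

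\begin{proposition}[\textbf{Lower bounds for the position distribution}]\label{pro:main}\mbox{}\\
There is $c\in(0,1]$ such that the following holds along every admissible sequence.

\noindent{\rm(a)} For $N$ large enough, $\cF(P)\ge cT-1$ for all $P$.

\noindent{\rm(b)} If $T$ stays bounded and $\max_k\E\|f_k-f\|_2^2\to0$ for some fixed $f\in H^1(\R^d)$, then
\[
\liminf\cF(P)\ge\|\nabla f\|_2^2+\frac g2\int f^4 .
\]
\end{proposition}

\section{Renormalized Hartree theory in two dimensions}\label{sec:2D}

In this section $d=2$. We write $D(W,\rho)=\iint W(y-x)\rho(x)\rho(y)\,dx\,dy$, so that $|D(W,\rho)|\le\|W\|_1\|\rho\|_2^2$. We often use the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\|f^2\|_p\le C_p\|\nabla f\|_2^{2-2/p}\qquad(\|f\|_2=1,\ 1\le p<\infty).
\end{equation}

\subsection{A many-particle Hardy inequality}

The fractional Hardy inequality \cite{Herbst} states that $|x|^{-s}\le C_s(-\Delta)^{s/2}$ on $L^2(\R^2)$ for $0<s<2$. Taking a tensor product gives
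\begin{equation}\label{eq:hardy}
|x_1|^{-3/2}|x_2|^{-1/2}\le C(-\Delta_1)^{3/4}(-\Delta_2)^{1/4}\le C(-\Delta_1-\Delta_2).
\end{equation}
Summing over pairs would give the next lemma with $k$ in place of $k^{9/10}$. We need the gain.

\begin{lemma}[\textbf{Hardy inequality with a nearest particle}]\label{lem:hardy}\mbox{}\\
For $k\ge2$, let $r_1\le\dots\le r_k$ be the ordered values of $|x_1|,\dots,|x_k|$. Then, on $L^2(\R^{2k})$,
\[
R_k:=\frac1{r_1}\sum_{j=2}^k\frac1{r_j}\le Ck^{9/10}(-\Delta).
\]
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_{i\ne j}|x_i|^{-3/2}|x_j|^{-1/2}$ and $\Phi=\sum_{i<j}(|x_i|^2+|x_j|^2)^{-1}$. Then $\Phi\le\Sigma$ pointwise, and
\begin{equation}\label{eq:twohardy}
\Sigma\le Ck(-\Delta),\qquad |\nabla\Phi|^2/\Phi^2\le4(-\Delta).
\end{equation}
The first bound is \eqref{eq:hardy}. For the second, add $\delta>0$ to each denominator in $\Phi$. The resulting function $\Phi_\delta$ is smooth and superharmonic, because $(|z|^2+\delta)^{-1}$ is superharmonic on $\R^4$. Expand $\|\nabla\psi-\psi\nabla\Phi_\delta/(2\Phi_\delta)\|_2^2\ge0$, integrate by parts, and let $\delta\to0$ using Fatou's lemma.

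If $|x_i|=r_j$, then $|\nabla_i\Phi|=2r_j\sum_{l\ne j}(r_l^2+r_j^2)^{-2}\ge(j-1)/(2r_j^3)$. By H\"older's inequality,
\[
\sum_{j\ge2}r_j^{-2}\le\Big(\sum_{j\ge2}\frac{(j-1)^2}{r_j^6}\Big)^{1/3}\Big(\sum_{j\ge2}\frac1{j-1}\Big)^{2/3}\le C(\log k)^{2/3}\Big(\frac{|\nabla\Phi|^2}{\Phi^2}\Big)^{1/3}\Sigma^{2/3}.
\]
Since $(r_1r_j)^{-1}=(r_1^{-3/2}r_j^{-1/2})^{2/3}(r_j^{-2})^{1/3}$, it follows that
\[
R_k\le\Sigma^{2/3}\Big(\sum_{j\ge2}r_j^{-2}\Big)^{1/3}\le C(\log k)^{2/9}\Big(\frac{|\nabla\Phi|^2}{\Phi^2}\Big)^{1/9}\Sigma^{8/9}.
\]
Integrate against $|\psi|^2$, and use H\"older's inequality, \eqref{eq:twohardy} and $8/9<9/10$.
\end{proof}

\subsection{Completing the square}

Let $m=\lfloor\sqrt N\rfloor$ and $n=N-2m$, with $N\ge9$. The next inequality is the core of the 2D proof.

\begin{lemma}[\textbf{Kinetic cost of pair correlations}]\label{lem:key}\mbox{}\\
There is $k\in\{m,\dots,2m-1\}$, depending only on $P$, with the following property. If $G:\R^2\to\R^2$ is bounded and Lipschitz, and $|G(x)|\le\Lambda/|x-z|$ for some $z\in\R^2$, then
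\[
T+\E\Big[\Big(\dv G+\frac{|G|^2}n\Big)(Y-X_1)\Big]\ge\E\Big[\|\nabla f_k\|_2^2+D(\dv G,\rho_k)\Big]-C(1+\Lambda^2)N^{-1/20}\,T,
\]
with a universal constant $C$.
\end{lemma}

\begin{proof}
\textbf{Step 1, choice of $k$.} By \eqref{eq:score} and \eqref{eq:GN}, $\E\|\rho_j\|_2^2+\E\|\rho_j\|_4^{4/3}\le CT$ for all $j$. Martingale increments are orthogonal, so for some $k\in\{m,\dots,2m-1\}$ the increment $\sigma=\rho_{k+1}-\rho_k$ satisfies $\E\|\sigma\|_2^2\le CT/m$. Splitting $|x-z|^{-1}$ at a radius and optimizing over it gives
\[
\|G*\sigma\|_\infty^2\le C\Lambda^2\|\sigma\|_{4/3}\|\sigma\|_4\le C\Lambda^2\|\sigma\|_2^{1/2}\|\sigma\|_4,
\]
where we used $\|\sigma\|_1\le2$. By H\"older's inequality,
\begin{equation}\label{eq:increment}
\E\|G*\sigma\|_\infty^2\le C\Lambda^2m^{-1/4}T.
\end{equation}

\noindent\textbf{Step 2, the square.} Put $G_j=G(Y-X_j)$ and
\[
\overline G=\frac1{N-1-k}\sum_{j=k+1}^{N-1}G_j,\qquad \widehat G=\E[\overline G\,|\,X_1,\dots,X_k,Y]=\E[G_{k+1}\,|\,X_1,\dots,X_k,Y].
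\]
Integration by parts gives $-2\E[S\cdot\overline G]=\E\dv G(Y-X_1)$. Expanding $\E|(S-S_k)-(\overline G-\widehat G)|^2\ge0$, we therefore find
\begin{equation}\label{eq:square}
T+\E\dv G(Y-X_1)+\E|\overline G-\widehat G|^2\ge\E\|\nabla f_k\|_2^2-2\E[S_k\cdot\widehat G].
\end{equation}
We have $\widehat G=(G*\rho')(Y)$, where $\rho'$ is the conditional density of $X_{k+1}$ given $X_1,\dots,X_k,Y$. Exchanging $X_{k+1}$ and $Y$ shows that $\rho'-\rho_k$ has the same law as $\sigma$. Also $-2\E[S_k\cdot(G*\rho_k)(Y)]=\E D(\dv G,\rho_k)$, again by parts. Hence \eqref{eq:increment} gives
\begin{equation}\label{eq:cross}
-2\E[S_k\cdot\widehat G]\ge\E D(\dv G,\rho_k)-C\Lambda m^{-1/8}T.
\end{equation}

\noindent\textbf{Step 3, the conditional variance.} Let $b=\E[G_1\cdot G_2]$. By \eqref{eq:hardy}, $|b|\le C\Lambda^2T$. By symmetry and $N-1-k\ge n$,
\begin{equation}\label{eq:var}
\E|\overline G-\widehat G|^2=\E|\overline G|^2-\E|\widehat G|^2\le n^{-1}\E|G_1|^2+\big(b-\E|\widehat G|^2\big)_+ .
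\end{equation}
To bound $\E|\widehat G|^2$ from below, we compare $\widehat G$ with an average of $G_1,\dots,G_k$ from which the most singular term is removed. Let $d_j=|Y-z-X_j|$, let $j^*$ minimize $d_j$ over $j\le k$, and set
\[
Z=\frac1k\sum_{j\le k,\ j\ne j^*}G_j .
\]
Let $R_k$ and $R_{k+1}$ be as in Lemma~\ref{lem:hardy}, formed with the distances $d_j$. We have
\[
k^2|Z|^2=\sum_{i\ne j}G_i\cdot G_j-2G_{j^*}\cdot\sum_{j\ne j^*}G_j+\sum_{j\ne j^*}|G_j|^2\le\sum_{i\ne j}G_i\cdot G_j+3\Lambda^2R_k,
\]
with all indices at most $k$. Thus $\E|Z|^2\le(1-1/k)b+3\Lambda^2k^{-2}\E R_k$. Next, by symmetry in $X_1,\dots,X_{k+1}$,
\[
\E\frac1{d_{k+1}d_{j^*}}=\frac1{k+1}\E\sum_{i=1}^{k+1}\frac1{d_i\min_{j\le k+1,\,j\ne i}d_j}\le\frac{2\,\E R_{k+1}}{k+1}.
\]
As $Z$ is a function of $X_1,\dots,X_k,Y$, this gives
\[
\E[Z\cdot\widehat G]=\E[Z\cdot G_{k+1}]\ge b-2\Lambda^2k^{-2}\E R_{k+1}.
\]
Lemma~\ref{lem:hardy}, applied to $\sqrt P$ with the remaining variables fixed, yields $\E R_k+\E R_{k+1}\le Ck^{19/10}T$. From $|\widehat G|^2\ge2Z\cdot\widehat G-|Z|^2$ we conclude that
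\[
b-\E|\widehat G|^2\le|b|/k+C\Lambda^2k^{-1/10}T\le C\Lambda^2m^{-1/10}T.
\]
Together with \eqref{eq:square}--\eqref{eq:var}, this proves the lemma.
\end{proof}

\subsection{The running coupling constant}

Given $\alpha_0\in\R$ and $0<r<1$, set
\[
\alpha(t)=\frac{\alpha_0}{1+\frac{\alpha_0}{4\pi n}\log(t/r)}\qquad(r\le t\le1),
\]
and extend $\alpha$ continuously by constants to $t<r$ and $t>1$. In our applications $\alpha_0$ is fixed and the denominator stays above a positive constant. Define
\[
G_{\alpha_0,r}(x)=\frac{\alpha(|x|)}{4\pi}\,\frac x{\max(|x|,r)^2},\qquad v_{\alpha_0,r}(x)=\frac{\alpha(|x|)^2}{8\pi^2n|x|^2}\,\one(r<|x|<1).
\]
Then $|G_{\alpha_0,r}|\le C/|x|$. Since $\alpha'(t)=-\alpha(t)^2/(4\pi nt)$ on $(r,1)$, we have
\begin{equation}\label{eq:riccati}
2\dv G_{\alpha_0,r}=\alpha_0\phi_r-v_{\alpha_0,r},\qquad \frac2n|G_{\alpha_0,r}|^2\le v_{\alpha_0,r}+\frac CN(1+\phi_r),\qquad \int v_{\alpha_0,r}=\alpha_0-\alpha(1).
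\end{equation}
We first use these fields with a small negative $\alpha_0$. In this subsection, $o(1)$ is uniform in $P$.

\begin{lemma}[\textbf{A priori bound on the pair distribution}]\label{lem:pair}\mbox{}\\
There is $C$, depending only on $q$ and $\kappa$, such that for each fixed $W\in L^1\cap L^q$,
\[
\E|W_\ell(Y-X_1)|\le\big(C\|W\|_1+o(1)\big)(1+T).
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the density of $Y-X_1$. Take $r=e^{-MN}$ and $\alpha_0=-\pi/M$, with $M$ to be fixed. The denominator of $\alpha$ is at least $1/2$ for large $N$. Apply Lemma~\ref{lem:key} to $G_{\alpha_0,r}(\cdot-z)$. Its right side is at least $-CT$, because $\|\dv G_{\alpha_0,r}\|_1\le C$. As $\alpha_0<0$ and $z$ is arbitrary, \eqref{eq:riccati} gives
\[
\|\varrho*\phi_r\|_\infty\le C_M(1+T).
\]
As in \eqref{eq:score}, $\|\nabla\sqrt\varrho\|_2^2\le T$. Hence $\|\varrho-\varrho*\phi_r\|_1\le2r\sqrt T$ and $\|\varrho\|_{2q'}\le C(1+T)$, where $q'=q/(q-1)$. Interpolating, $\|\varrho-\varrho*\phi_r\|_{q'}\le Cr^\vartheta(1+T)$ with $\vartheta=1/(2q'-1)$. Therefore
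\[
\int|W_\ell|\varrho\le\big(C_M\|W\|_1+C\ell^{-2}r^\vartheta\|W\|_q\big)(1+T),
\]
and we choose $M=(2\kappa+1)/\vartheta$.
\end{proof}

Now take $\alpha_0=a$ and $r=\ell$. This is allowed, since $\kappa<\kappa^*$ implies $1+a\kappa/(4\pi)>0$. With $v=v_{a,\ell}$, define the renormalized Hartree functional
\[
\cH_N[f]=\|\nabla f\|_2^2+\tfrac12D(w_\ell-v,f^2).
\]
By \eqref{eq:riccati}, $\int(w_\ell-v)=\alpha(1)\to g$.

\begin{lemma}[\textbf{Reduction to the renormalized functional}]\label{lem:reduction}\mbox{}\\
With $k$ as in Lemma~\ref{lem:key}, we have $\cF(P)\ge\E\,\cH_N[f_k]-o(1)(1+T)$.
\end{lemma}

\begin{proof}
Given $\eps>0$, pick $\widetilde w\in C_c^\infty$ with $\int\widetilde w=a$ and $\|w-\widetilde w\|_1\le\eps$. The field
\[
F=\frac{x}{2\pi|x|^2}*(\widetilde w-a\phi_1)
\]
is Lipschitz and has divergence $\widetilde w-a\phi_1$. As this function has integral zero, $|F|\le C_\eps(1+|x|)^{-2}$. Let $G=G_{a,\ell}+(2\ell)^{-1}F(\cdot/\ell)$ and $U=(1+|x|)^{-3}$. By \eqref{eq:riccati},
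\[
|G|\le\frac{C_\eps}{|x|},\qquad 2\dv G=\widetilde w_\ell-v,\qquad 2\dv G+\frac2n|G|^2\le\widetilde w_\ell+\frac{C_\eps}N(1+U_\ell).
\]
Insert this in Lemma~\ref{lem:key}. On the left, apply Lemma~\ref{lem:pair} to $U$ and to $w-\widetilde w$. On the right, use $\E|D(w_\ell-\widetilde w_\ell,\rho_k)|\le C\eps T$. The claim follows with an error $(C\eps+o(1))(1+T)$, where $C$ does not depend on $\eps$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Conclusion: proof of Proposition~\ref{pro:main} in 2D}

\begin{lemma}[\textbf{Stability of the renormalized functional}]\label{lem:hartree}\mbox{}\\
For some $c>0$ and all large $N$, $\cH_N[f]\ge c\|\nabla f\|_2^2$ for all real normalized $f\in H^1$. If such functions $f^{(N)}$ converge in $L^2$ to $f\in H^1$, then $\liminf\cH_N[f^{(N)}]\ge\|\nabla f\|_2^2+\frac g2\int f^4$.
\end{lemma}

\begin{proof}
Let $t=\|\nabla f\|_2$. We have $\|f\|_4^2\le Ct$ and $\|f(\cdot+y)-f\|_4^2\le Ct\min(1,|y|t)$. If $\ell t\le\delta$, it follows that
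\[
\Big|D(w_\ell,f^2)-a\int f^4\Big|\le Ct^2\int|w(z)|\min(1,\delta|z|)^{1/2}dz=:\eps(\delta)t^2,
\]
where $\eps(\delta)\to0$ as $\delta\to0$. Since $D(v,f^2)\le\int v\int f^4$, we get
\[
\cH_N[f]\ge t^2+\frac{g-o(1)}2\int f^4-\eps(\delta)t^2 .
\]
As $g>-a^*$, this is at least $ct^2$ for a small fixed $\delta$. If instead $\ell t>\delta$, then $D(v,f^2)\le\|v\|_\infty\le C/(N\ell^2)\le Ct^2/(N\delta^2)$. Condition \eqref{eq:stab2} is scale invariant, so $\cH_N[f]\ge(\eta-o(1))t^2$.

For the second claim we may now assume that $f^{(N)}$ is bounded in $H^1$. It then converges weakly in $H^1$ and strongly in $L^4$. The kernels $w_\ell-v$ are bounded in $L^1$, their integrals tend to $g$, and their $L^1$ norms outside any fixed ball $B_\delta$ tend to zero. So the interaction term converges to $\frac g2\int f^4$.
\end{proof}

For small $\eta'>0$, the potential $(1+\eta')w$ still satisfies the assumptions of Theorem~\ref{thm:2D}(i). Applied to it, Lemmas~\ref{lem:reduction} and~\ref{lem:hartree} give
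\[
(1+\eta')\cF(P)-\eta'T\ge-o(1)(1+T),
\]
which proves (a). In (b), $f_k\to f$ in $L^2$ in probability. By Lemma~\ref{lem:hartree}, $\cH_N[f_k]$ is nonnegative, and for any $\eps>0$ it exceeds $\|\nabla f\|_2^2+\frac g2\int f^4-\eps$ with probability tending to one. Now use Lemma~\ref{lem:reduction}.\hfill\qed

\section{Dense clusters and scatterers in three dimensions}\label{sec:3D}

In this section $d=3$ and $a>0$. We set $\eps_0=a/(4\|w\|_1)$ and $\psi=f_{N-1}$, so that $T=\E\|\nabla\psi\|_2^2$.

\subsection{A single scatterer}

The following is a version of Dyson's lemma \cite{Dyson,LY} for weak potentials without a sign.

\begin{lemma}[\textbf{Energy in a ball}]\label{lem:ball}\mbox{}\\
There is $C_1$, depending only on $w$, such that for $s\ge\ell$ and real $u\in H^1(B_s)$,
\begin{equation}\label{eq:crude}
\frac{C_1}\ell\int_{B_s}|\nabla u|^2+\int(w_\ell-\eps_0|w_\ell|)u^2\ge\frac a2\int\phi_su^2 .
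\end{equation}
On $[0,1/C_1)$ the function $g_3$ is continuous and at least $a/2$. For $0<\lambda'<1/C_1$,
\begin{equation}\label{eq:dyson}
\frac2{\lambda'\ell}\int_{B_s}|\nabla u|^2+\int w_\ell u^2\ge\big(g_3(\lambda')-o(1)\big)\int\phi_su^2
\end{equation}
as $s/\ell\to\infty$, uniformly in $u$.
\end{lemma}

\begin{proof}
By scaling let $\ell=1$. Write $u=\bar u+\xi$, with $\bar u$ the mean over $B_s$. The Sobolev--Poincar\'e inequality gives $\|\xi\|_{L^6(B_s)}\le C\|\nabla u\|_{L^2(B_s)}$, with $C$ independent of $s$. Since $\int(w-\eps_0|w|)=3a/4$,
\[
\int(w-\eps_0|w|)u^2\ge\frac a2\bar u^2-C\|\xi\|_6^2,\qquad \bar u^2\ge\int\phi_su^2-\frac Cs\|\xi\|_6^2 .
\]
This proves \eqref{eq:crude}. Taking $u=1+\varphi$ and $s\to\infty$ gives $g_3\ge a/2$. The function $g_3$ is concave in $1/\lambda$, hence continuous on $(0,1/C_1)$. Sobolev's inequality gives $a-C\lambda\le g_3(\lambda)\le a$ for small $\lambda$.

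For \eqref{eq:dyson}, consider $s\to\infty$ and functions with $\int\phi_su^2=1$ and $\bar u\ge0$ for which the left side is bounded above. By \eqref{eq:crude}, $\int_{B_s}|\nabla u|^2$ is bounded, so $\bar u\to1$. Along a subsequence, $\xi$ converges weakly in $H^1_{\rm loc}$ to some $\varphi\in L^6$ with $\nabla\varphi\in L^2$. Such a $\varphi$ is a limit of test functions in the norm $\|\nabla\cdot\|_2$. Hence the lower limit of the left side is at least $g_3(\lambda')$.
\end{proof}

\subsection{Removing dense clusters}

Fix $R_0\ge1$ with $e^{2/R_0}\le1+\eps_0$, and let $r=R_0\ell$. For $s>0$, define the local particle count
\[
m_s(y)=\sum_{j<N}e^{-|y-X_j|/s}.
\]

\begin{lemma}[\textbf{Dense clusters cost little kinetic energy}]\label{lem:cluster}\mbox{}\\
There are positive constants $\gamma,K_0,C_2$, depending only on $w$ and with $\gamma K_0\ge2$, such that the following holds for $K\ge K_0$. Let $J$ be a subset of $\{j<N:m_r(X_j)\le\gamma K\}$ determined by $X_1,\dots,X_{N-1}$. Let $J^c=\{1,\dots,N-1\}\setminus J$ and $\Omega=\bigcup_{j\in J^c}B(X_j,r)$. Then
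\[
\E\sum_{j\in J^c}w_\ell(Y-X_j)\ge-\frac{C_2K}\ell\,\E\int_\Omega|\nabla\psi|^2 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1, weighted stability.} Set
\[
\nu(y)=\sum_{i=1}^Ne^{-|y-X_i|/r},\qquad\theta_i=\min\big(1,K/\nu(X_i)\big),\qquad\chi_i=\sqrt{1-\theta_i}.
\]
Apply \eqref{eq:stab3} to $\sum_i\chi_i\phi_\delta(\cdot-X_i)$ and let $\delta\to0$. Almost surely the differences $X_i-X_j$, $i\neq j$, are Lebesgue points of $w_\ell$, and we get
\begin{equation}\label{eq:weighted}
\sum_{i\ne j}w_\ell(X_i-X_j)\ge\sum_{i\ne j}(1-\chi_i\chi_j)w_\ell(X_i-X_j)-\frac{\|w\|_\infty}{\ell^3}\,\#\{i:\nu(X_i)>K\}.
\end{equation}

\noindent\textbf{Step 2, counting.} Tile $\R^3$ by cubes $Q$ of side $r/2$, and let $N_Q$ be the number of particles in $Q$. The constant $C_0=\sup_z\sum_Q\sup_{x\in Q}e^{-|x-z|/r}$ is universal. Let $\gamma=1/(4eC_0)$ and $\gamma K\ge2$. We claim that
\begin{equation}\label{eq:count}
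\#\{i:\nu(X_i)>K\}\le\frac{12C_0}K\sum_{i\ne j}\theta_i\,\one(|X_i-X_j|<r)\,\one(\nu(X_j)>2\gamma K).
\end{equation}
Call $Q$ heavy if $N_Q>K/(2C_0)$, and let $\cD$ be the set of particles in heavy cubes. The other particles contribute at most $K/2$ to $\nu$ at any point. Hence
\[
\#\{i\notin\cD:\nu(X_i)>K\}\le\frac2K\sum_{j\in\cD}\sum_{i\notin\cD}e^{-|X_i-X_j|/r}\le|\cD|,
\]
and the left side of \eqref{eq:count} is at most $2|\cD|$. Next let $\nu_Q=\max(K,\sup_Q\nu)$. There are at most $2C_0|\cD|/K$ heavy cubes, so
\[
\sum_{Q\text{ heavy}}\nu_Q\le\sum_{Q\text{ heavy}}\Big(K+\sum_{j\in\cD}\sup_{x\in Q}e^{-|x-X_j|/r}\Big)\le3C_0|\cD| .
\]
For $i\ne j$ in the same heavy cube $Q$, both indicators in \eqref{eq:count} equal one and $\theta_i\ge K/\nu_Q$. By Cauchy--Schwarz, the sum in \eqref{eq:count} is at least $\sum_{Q\text{ heavy}}KN_Q^2/(2\nu_Q)\ge K|\cD|/(6C_0)$. This proves the claim.

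\smallskip
\noindent\textbf{Step 3, a one-body problem.} If $j\in J$, then $\nu(X_j)\le\gamma K+1\le2\gamma K\le K$. So $\chi_j=0$, and the last indicator in \eqref{eq:count} vanishes. Take expectations in \eqref{eq:weighted} and \eqref{eq:count}, and use symmetry to set $i=N$. The terms with $j\in J$ cancel, leaving
\begin{equation}\label{eq:onebody}
\E\sum_{j\in J^c}w_\ell(Y-X_j)\ge\E\sum_{j\in J^c}\Big((1-\chi_N\chi_j)w_\ell-\frac CK\theta_N\phi_r\Big)(Y-X_j).
\end{equation}
The function $\Theta=\min(1,K/(1+m_r))$ is determined by $X_1,\dots,X_{N-1}$, and $\theta_N=\Theta(Y)$. Both $\log\Theta$ and $\log\nu$ are $r^{-1}$-Lipschitz, and $1-\chi_N\chi_j$ lies between $\theta_N$ and $\theta_j$. For $|Y-X_j|\le\ell$, the ratio $(1-\chi_N\chi_j)/\Theta(X_j)$ is thus in $[e^{-2/R_0},e^{2/R_0}]\subset[1-\eps_0,1+\eps_0]$. For $|Y-X_j|<r$, we have $\theta_N\le e\,\Theta(X_j)$. If $K_0$ is large enough, the $j$-th term on the right of \eqref{eq:onebody} is therefore at least
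\[
\Theta(X_j)\Big(w_\ell-\eps_0|w_\ell|-\frac a2\phi_r\Big)(Y-X_j).
\]
Given $X_1,\dots,X_{N-1}$, the density of $Y$ is $\psi^2$. By \eqref{eq:crude}, the conditional expectation of this term is at least $-C_1\ell^{-1}\Theta(X_j)\int_{B(X_j,r)}|\nabla\psi|^2$. Finally,
\[
\sum_{j<N}\Theta(X_j)\one_{B(X_j,r)}(y)\le e^2\Theta(y)m_r(y)\le e^2K,
\]
which gives the lemma with $C_2=e^2C_1$.
\end{proof}

\subsection{Conclusion: proof of Proposition~\ref{pro:main} in 3D}

Let $\lambda_0=\min(1/C_1,1/(C_2K_0))$. Lemma~\ref{lem:cluster} with $K=K_0$ and $J=\emptyset$ gives $\cF(P)\ge T/2$ for large $N$, which proves (a). We turn to (b).

\smallskip
\noindent\textbf{Step 1, a bounded potential.} Fix $M\ge1$ and $\lambda'\in(\lambda,\lambda_0)$. Choose
\[
\begin{aligned}
K&=K_0,& L&=1+e^{-2}&&\text{if }\lambda>0,\\
K&=\big(N\ell\max(1,N\ell^3)\big)^{1/2},\quad& L&=\gamma K&&\text{if }\lambda=0.
\end{aligned}
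\]
In the second case $\max(1,N\ell^3)\ll K\ll N\ell$. In both cases $s=(L/(MN))^{1/3}$ satisfies $s\to0$ and $s/\ell\to\infty$. Define
\[
J=\{j<N:m_s(X_j)\le L\},\qquad \cV=\frac1{N-1}\sum_{j\in J}\phi_s(\cdot-X_j).
\]
For large $N$ we have $m_r\le m_s$, so Lemma~\ref{lem:cluster} applies to $J$. Any point lies in at most $e^2L$ of the balls $B(X_j,s)$, $j\in J$. Hence $0\le\cV\le CM$.

We use Lemma~\ref{lem:cluster} for $j\in J^c$, and \eqref{eq:dyson} for $\psi$ in $B(X_j,s)$ for $j\in J$. This gives
\begin{equation}\label{eq:soft}
\cF(P)\ge\E\int_{\R^3\setminus\Omega'}|\nabla\psi|^2+\frac{g_3(\lambda')}2\,\E\int\cV\psi^2-o(1),
\end{equation}
with a random set $\Omega'$ of volume at most $C/M$. Indeed, if $\lambda=0$, the kinetic energy used is at most $C_{\lambda'}KT/(N\ell)\to0$, and we take $\Omega'=\emptyset$. If $\lambda>0$, take $\Omega'=\bigcup_{j<N}B(X_j,s)$. For $j\in J$, all other $X_i$ with $i<N$ are then at distance at least $2s$ from $X_j$. So the balls $B(X_j,s)$, $j\in J$, and the set $\Omega$ are disjoint subsets of $\Omega'$. The fractions of kinetic energy used on them are $1/(\lambda'\ell(N-1))$ and $C_2K_0/(2\ell(N-1))$, and both are eventually below one.

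\smallskip
\noindent\textbf{Step 2, the limit.} Since $\int m_s\le8\pi Ns^3$, the set $\{m_s>L-1\}$ also has volume at most $C/M$. Let $\delta_M$ be the supremum of $\int_O(f^2+|\nabla f|^2)$ over sets $O$ of volume at most $C/M$, so that $\delta_M\to0$ as $M\to\infty$. By symmetry, and because $\E\|\psi^2-f^2\|_1\to0$,
\[
\PP(1\notin J)\le\PP\big(m_s(Y)>L-1\big)=\E\int_{\{m_s>L-1\}}\psi^2\le\delta_M+o(1).
\]
Moreover $\|\E\cV-\phi_s*\rho_0\|_1=\PP(1\notin J)$, and $\phi_s*\rho_0\to f^2$ in $L^1$. As $\cV\le CM$, we get for every $H>0$
\[
\liminf\E\int\cV\psi^2=\liminf\int f^2\,\E\cV\ge\int\min(f^2,H)f^2-H\delta_M .
\]
For the kinetic term we use
\[
\int_{\R^3\setminus\Omega'}|\nabla\psi|^2\ge2\int\nabla\psi\cdot\nabla f-\|\nabla f\|_2^2-2\delta_M^{1/2}\|\nabla\psi\|_2 .
\]
Since $\E\psi\rightharpoonup f$ in $H^1$, the expectation of the right side has lower limit at least $\|\nabla f\|_2^2-C\delta_M^{1/2}$. Insert both bounds in \eqref{eq:soft}. Then let $M\to\infty$, $H\to\infty$ and $\lambda'\downarrow\lambda$, in this order.\hfill\qed

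\section{The NLS limit}\label{sec:limit}

\subsection{Upper bounds and collapse}

At the scales we need, a linearized Jastrow factor is a sufficient trial state.

\begin{lemma}[\textbf{Trial states}]\label{lem:trial}\mbox{}\\
Let $u\in C_c^\infty(\R^d)$ be normalized and $\rho=|u|^2$. Let $\omega$ be real, even, Lipschitz and compactly supported, with $\|\omega\|_\infty+N\|\nabla\omega\|_2^2\le C_3$. Set
\[
\tau=\|\rho\|_\infty\big(N^2\|\omega\|_1+N\|\nabla\omega\|_1\big),\qquad U=(N-1)|\nabla\omega|^2+\tfrac12w_\ell(1+\omega)^2 .
\]
There is $C$, depending only on $C_3$ and $\|w\|_1$, such that for $\tau\le1/C$,
\[
\frac{E(N)}N\le\langle u,hu\rangle+\iint U(x-y)\rho(x)\rho(y)\,dx\,dy+C\tau\big(1+\langle u,hu\rangle+\|\rho\|_\infty\big).
\]
\end{lemma}

\begin{proof}
Take $\Psi=u^{\otimes N}\Phi$, with $\Phi=1+\sum_{i<j}\omega_{ij}$ and $\omega_{ij}=\omega(x_i-x_j)$. Let $\E_0$ be the expectation for $\rho^{\otimes N}$, and let $\Xi=\Phi-1-\omega_{12}$. Then
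\[
\E_0\big[|\Xi|+\Xi^2\,\big|\,x_1,x_2\big]\le C\tau,\qquad \E_0\big[|\Phi^2-1|\,\big|\,x_1\big]\le C\tau.
\]
Indeed, each factor $|\omega_{ij}|$ can be integrated over a free variable, at the cost $\|\rho\|_\infty\|\omega\|_1$. The only exceptions are the $O(N^2)$ products $\omega_{ij}^2$ and $\omega_{1j}\omega_{2j}$, in which we bound one factor by $C_3$. In the same way,
\[
\E_0\big[|\Phi\nabla_1\Phi|\,\big|\,x_1\big]\le C\tau,\qquad \E_0|\nabla_1\Phi|^2\le(N-1)\E_0|\nabla\omega(x_1-x_2)|^2+\tau^2 .
\]
Insert these bounds in $\|\Psi\|_2^2=\E_0\Phi^2$ and in $\langle\Psi,(h_1+\frac12w_\ell(x_1-x_2))\Psi\rangle$, using
\[
(\nabla_1+iA(x_1))\Psi=\Phi\,(\nabla_1+iA(x_1))u^{\otimes N}+u^{\otimes N}\nabla_1\Phi.\qedhere
\]
\end{proof}

We claim that, in the setting of Theorem~\ref{thm:2D}(i) or~\ref{thm:3D}(i),
\begin{equation}\label{eq:upper}
\limsup E(N)/N\le\eNLS(g).
\end{equation}
For $\kappa=0$ or $\lambda=0$, take $\omega=0$ and optimize over $u$. We treat the other cases together with the statements on collapse.

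\smallskip
\noindent$\bullet$ Let $d=2$ and $0<\kappa\le\infty$. For $t\in\R$, let $\omega=t$ for $|x|\le N\ell$, let $\omega=0$ for $|x|\ge N^{-2}$, and let $\omega$ be affine in $\log|x|$ in between. For fixed $u$ we have $\tau\to0$, and $N\|\nabla\omega\|_2^2\to2\pi t^2/\kappa$. Hence
\[
\limsup E(N)/N\le\eNLS\big(a(1+t)^2+4\pi t^2/\kappa\big).
\]
If $\kappa<\kappa^*$, the minimum of the argument over $t$ is $g_2(\kappa)$, which gives \eqref{eq:upper}. If $\kappa>\kappa^*$, the argument is below $-a^*$ for some $t$. Then $\eNLS=-\infty$: the functions $u_L=L^{-1}u(\cdot/L)$, $L\to0$, with a suitable $u\in C_c^\infty$, have energy at most $-cL^{-2}$, because $\int(|A|^2+V)|u_L|^2=o(L^{-2})$. This proves Theorem~\ref{thm:2D}(ii).

\smallskip
\noindent$\bullet$ Let $d=3$, $a>0$ and $0<\lambda<\lambda_0$. By \eqref{eq:crude} the functional in \eqref{eq:g3} is convex, so the infimum may be restricted to even $\varphi$. For $\omega=\varphi(\cdot/\ell)$ we have $\tau=O(N^{-1})$, and $2\int U$ converges to the value of that functional. This gives \eqref{eq:upper}.

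\smallskip
\noindent$\bullet$ In the setting of Theorem~\ref{thm:3D}(ii), put $\eps=(N\ell)^{-1}$. Then $\eps\to0$ and $\ell=o(\eps^5)$. As $w\ne0$, there is an even $\varphi\in C_c^\infty$ with $\|\nabla\varphi\|_2^2+\int w\varphi<0$. For $\omega=\eps\varphi(\cdot/\ell)$ we have $\int U\le-c\eps$ and $\int|x||U|\le C\ell$. Let $u$ be a fixed profile scaled to width $L=\delta\eps$ around a Lebesgue point of $|A|^2+V$. Then $\tau\le C_\delta\ell\eps^{-4}=o(\eps)$, and
\[
E(N)/N\le CL^{-2}-c\eps L^{-3}+C\ell L^{-4}+C\tau L^{-3}=\eps L^{-3}\big(C\delta-c+o(1)\big).
\]
For small fixed $\delta$ this tends to $-\infty$, which proves Theorem~\ref{thm:3D}(ii).

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let $\ell=e^{-\kappa N}$ with $\kappa>0$. By scaling, $\ell^{-2}E_0(N)$ is the bottom of the spectrum of \eqref{eq:H} with $A=0$ and $V=0$. Neither Proposition~\ref{pro:main} nor the upper bounds use the growth of $V$. So for large $N$ this number is at least $-N$ if $\kappa<\kappa^*$, and at most $-N$ if $\kappa>\kappa^*$. Thus $N^{-1}\log(-E_0(N))\to-2\kappa^*$.
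\end{proof}

\subsection{Lower bound for condensed states}

For a possibly mixed bosonic $N$-particle state $\Gamma$ with $\Tr[h\Gamma^{(1)}]<\infty$, let
\[
e_\ell(\Gamma)=\Tr[h\Gamma^{(1)}]+\tfrac12\Tr[w_\ell\Gamma^{(2)}]=N^{-1}\Tr[H_N\Gamma].
\]

\begin{lemma}[\textbf{Restoring the external fields}]\label{lem:condensed}\mbox{}\\
Along an admissible sequence, eventually $e_\ell(\Gamma)\ge c\Tr[h\Gamma^{(1)}]-1$. If $\langle u,\Gamma^{(1)}u\rangle\to1$ for some normalized $u$, then $\liminf e_\ell(\Gamma)\ge\ENLS^g[u]$.
\end{lemma}

\begin{proof}
Write $\Gamma=\sum_i|\Psi_i\rangle\langle\Psi_i|$, $P=\sum_i|\Psi_i|^2$ and $p_A=-i\nabla+A$. The diamagnetic inequality and the convexity inequality for gradients \cite[Theorems 7.21 and 7.8]{LL} give
\begin{equation}\label{eq:dia}
T\le\Tr\big[(p_A-\mathbf b)^2\,\Gamma^{(1)}\big]\qquad\text{for all }\mathbf b\in L^\infty(\R^d,\R^d).
\end{equation}
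Since $e_\ell(\Gamma)=\Tr[h\Gamma^{(1)}]-T+\cF(P)$, the first claim follows from Proposition~\ref{pro:main}(a) and $\mathbf b=0$.

For the second claim we may assume that $\Tr[h\Gamma^{(1)}]$ is bounded. Then $\Gamma^{(1)}\to|u\rangle\langle u|$ in trace norm, and $u$ is in the form domain of $h$. Minkowski's inequality in the variables $i,x_{k+1},\dots,x_{N-1}$ gives $\langle u,\Gamma^{(1)}u\rangle\le\E\langle|u|,f_k\rangle^2\le\E\langle|u|,f_k\rangle$. Therefore
\[
\max_k\E\|f_k-|u|\|_2^2\le2\big(1-\langle u,\Gamma^{(1)}u\rangle\big)\to0,
\]
and Proposition~\ref{pro:main}(b) applies with $f=|u|$.

In the Hilbert--Schmidt class, $\sqrt{\Gamma^{(1)}}$ converges strongly and $p_A\sqrt{\Gamma^{(1)}}$ converges weakly. So the expectation of the first order operator $p_A^2-(p_A-\mathbf b)^2$ converges. With \eqref{eq:dia} and Fatou's lemma for $V$, we obtain
\[
\liminf e_\ell(\Gamma)\ge\ENLS^g[u]+\|\nabla|u|\|_2^2-\|(p_A-\mathbf b)u\|_2^2 .
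\]
Let $\mathbf v=\operatorname{Re}(\bar u\,p_Au)/|u|^2$ where $u\ne0$, and $\mathbf v=0$ elsewhere. Almost everywhere,
\[
|(p_A-\mathbf b)u|^2=|\nabla|u||^2+|u|^2|\mathbf v-\mathbf b|^2 .
\]
Take $\mathbf b=\mathbf v\,\one(|\mathbf v|\le R)$ and let $R\to\infty$.
\end{proof}

\subsection{Conclusion: proof of Theorems~\ref{thm:2D}(i), \ref{thm:3D}(i) and~\ref{thm:states}}\mbox{}

\smallskip
\noindent\textbf{Step 1, optimal sequences.} Let $e_*$ be the infimum of $\liminf e_\ell(\Gamma)$ over all admissible sequences $(N,\ell)$ and all states $\Gamma$. By Lemma~\ref{lem:condensed} and \eqref{eq:upper},
\begin{equation}\label{eq:chain}
-1\le e_*\le\liminf E(N)/N\le\limsup E(N)/N\le\eNLS(g).
\end{equation}
A diagonal argument gives an admissible sequence with $e_\ell(\Gamma)\to e_*$. Consider any such sequence. By Lemma~\ref{lem:condensed}, $\Tr[h\Gamma^{(1)}]$ is bounded, so the $\Gamma^{(1)}$ are relatively compact in trace norm. Under this condition, the quantum de Finetti theorem \cite[Theorem 2.2 and Corollary 2.4]{LNR14} provides a subsequence and a Borel probability measure $\mu$ on the unit sphere of $L^2(\R^d)$ for which \eqref{eq:deF} holds.

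\smallskip
\noindent\textbf{Step 2, selecting one condensate.} Fix $u_0$ in the support of $\mu$, and $p\ge1$. Let $\Pi=|u_0^{\otimes p}\rangle\langle u_0^{\otimes p}|$ act on the last $p$ particles. Tracing out these particles from $\Pi\Gamma\Pi$ and from $(1-\Pi)\Gamma(1-\Pi)$ gives $t\Gamma'$ and $(1-t)\Gamma''$, where $\Gamma',\Gamma''$ are bosonic states of $N-p$ particles and $0\le t\le1$. (If $t=1$, set $\Gamma''=\Gamma'$.) We have
\[
e_\ell(\Gamma)=t\,e_\ell(\Gamma')+(1-t)\,e_\ell(\Gamma''),\qquad t\to t_p:=\int|\langle u_0,u\rangle|^{2p}\,d\mu(u)>0 .
\]
The sequence $(N-p,\ell)$ is admissible, so $\liminf e_\ell(\Gamma'')\ge e_*$. It follows that $\limsup e_\ell(\Gamma')\le e_*$. Furthermore, by \eqref{eq:deF} and Jensen's inequality,
\[
\langle u_0,\Gamma'^{(1)}u_0\rangle\to t_{p+1}/t_p\ge t_p^{1/p}.
\]
The right side tends to $1$ as $p\to\infty$, because $u_0$ is in the support of $\mu$. Letting $p$ grow slowly, we obtain an admissible sequence with $\langle u_0,\Gamma'^{(1)}u_0\rangle\to1$ and $\limsup e_\ell(\Gamma')\le e_*$. Lemma~\ref{lem:condensed} then gives $\ENLS^g[u_0]\le e_*$.

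\smallskip
\noindent\textbf{Step 3, end of the proof.} We have shown that $\eNLS(g)\le\ENLS^g[u_0]\le e_*$. By \eqref{eq:chain}, $E(N)/N\to\eNLS(g)=e_*$, and every $u_0$ in the support of $\mu$ is a minimizer. The states of Theorem~\ref{thm:states} now satisfy $e_\ell(\Gamma_N)\to e_*$, so Steps 1 and 2 apply to them and to each of their subsequences. This proves that theorem as well.\hfill\qed

\end{document}
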